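\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{proposition}{Proposition}[chapter]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Spec}{Spec}

\title{The Grayson and Friedlander--Suslin Spectral Sequences of a Regular Arithmetic Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

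\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a regular quasi-projective scheme over $\Z$. We prove that the Friedlander--Suslin complexes of equidimensional cycles compute the higher Chow groups of $X$, with integer coefficients and without sheafification, and that they are the layers of the Friedlander--Suslin filtration on $K(X)$. Grayson's filtration, motivically localized, is equivalent to this filtration. Motivic cohomology defined by finite correspondences also agrees with the higher Chow groups of $X$. No condition is imposed on the fibres of $X$, and resolution of singularities is not assumed.
\end{abstract}

\chapter*{Preface}

The $K$-theory of a smooth variety carries two explicit filtrations. Grayson's \cite{Gr} is built from modules with commuting automorphisms. That of Friedlander and Suslin \cite{FS} is built from perfect complexes on $X\times\Delta^\bullet\times\A^n$ whose support is quasi-finite over $X\times\Delta^\bullet$. Its layers are the complexes $C_*z_{\rm equi}(\A^n,0)$ of equidimensional cycles. Suslin \cite{Su} matched the two $E_2$-terms, which are higher Chow groups \cite{FS,Vo}. Podkopaev \cite{Po}, building on Walker \cite{Wa}, matched the filtrations over fields admitting resolution of singularities. Over perfect fields the resulting spectral sequence is the slice spectral sequence, by Levine \cite{Le08} and Garkusha--Panin \cite{GP}.

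Both definitions make sense for any regular scheme, but these comparisons need a ground field. The moving lemmas behind them use projections and translations, and these are not available at a point where $X$ is regular and its fibre over $\Z$ is singular. In mixed characteristic, Levine \cite{Le01} constructed a spectral sequence from Bloch's complexes. Spitzweck \cite{Sp} and Bachmann--Elmanto--Morrow \cite{BEM} constructed motivic cohomology spectra, and Taylor \cite{Ta} identified the associated Borel--Moore homology with higher Chow groups. Finite correspondences have been compared with the homotopical theories rationally \cite{CD}, and by Zhang \cite{Zh} in the $\PP^1$-stable category after inverting all residue characteristics. We prove an integral comparison.

Let $X$ be regular and quasi-projective over $\Z$, and let $CH^n(X,i)$ be the Zariski hyperhomology of Bloch's complex. The filtrations in the following statements are defined in Section~\ref{s:filt}.

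\begin{thmA}
For all $n,i\ge0$ there is an isomorphism
$$H_i\bigl(C_*z_{\rm equi}(\A^n,0)(X)\bigr)\cong CH^n(X,i).$$
The Friedlander--Suslin filtration $\mathcal K^*(X)$ is equivalent to the Borel--Moore motivic filtration of $K(X)$, and its $n$-th layer is $C_*z_{\rm equi}(\A^n,0)(X)$.
\end{thmA}

\begin{thmB}
The motivically localized Grayson filtration $\mathcal W^*(X)$ is equivalent to $\mathcal K^*(X)$. The two filtrations therefore give the same strongly convergent spectral sequence
$$E_2^{pq}=CH^{-q}(X,-p-q)\Rightarrow K_{-p-q}(X).$$
Moreover, in the category of effective motives defined by finite correspondences,
$$\mathrm{Hom}_{DM^{\rm eff}(X)}(\Z,\Z(n)[j])\cong CH^n(X,2n-j).$$
\end{thmB}

Quasi-finite supports pull back along every morphism. Hence this spectral sequence is contravariant for all morphisms of regular quasi-projective schemes.

We point out two limits of these statements. In defining $\mathcal W^*$ we sheafify before applying $C_*$. Over a perfect field the order is immaterial, but we do not prove this in mixed characteristic. Also, we do not compare the Borel--Moore filtration with the slice filtration formed in $\SH(X)$; that is the question of absolute purity.

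The proof moves cobordism classes in place of individual cycles. The Hopkins--Morel isomorphism, proved integrally by Bachmann and Hopkins \cite{BH}, shows that this is enough. A cobordism class on the boundary of a simplex is stably the residue of a unimodular row, and a unimodular row extends to a Zariski neighbourhood. From this we represent the class, in motivic cohomology, by projective quasi-smooth schemes. Such schemes can be moved over any base.

Chapter 1 collects the results we quote, constructs the complete intersection models that replace resolution of singularities, and defines the filtrations. Chapter 2 contains the proof. Steps 1--4 produce the quasi-smooth representatives, Step 5 moves them, and Steps 6 and 7 deduce Theorems A and B.

\chapter{Preliminaries}

\section{Borel--Moore theories}

Schemes are quasi-projective over $\Z$, and limits and colimits of spectra are homotopy limits and colimits. An \emph{affine bundle} is a torsor under a vector bundle. For a presheaf of spectra $\mathcal F$ on $Sm/X$ put
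$$C_*\mathcal F(U)=|\mathcal F(U\times\Delta^\bullet)|,\qquad L\mathcal F=C_*(\mathcal F_{\rm Nis}),$$
where $\mathcal F_{\rm Nis}$ denotes Nisnevich hypercohomology. Colimits of spectra preserve Nisnevich excision, so $L$ is the motivic localization.

For $E\in\SH(\Z)$ write $E\tw w=(\PP^1)^{\wedge w}\wedge E$. Let $f_w\KGL$ be the slice tower over $\Z$. Its layers are $H\tw w$, where $H$ is the motivic cohomology spectrum \cite{Sp,BEM}.

We may assume $X$ connected. Choose a closed embedding of $X$ in a smooth scheme $A_0$. Let $i:X\to A=A_0\times\A^1$ be its composite with the zero section, and let $c$ be the codimension of $i$. Put
$$\bE=i^!E\tw c\in\SH(X).$$
For $E=H$ and $E=\MGL$ we write $\bH$ and $\bM$. If $E$ is an $\MGL$-module, $\bE$ is a twist of the exceptional pullback of $E$ to $X$. It is then independent of $i$ and compatible with smooth base change. For $X=\Spec\Z$ we have $\bH=H$.

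If $V$ is an $X$-scheme and $Z\subset V$ is closed, $\bE^w_Z(V)$ denotes the sections with support in $Z$ of the pullback of $\bE\tw w$. If $Y$ is smooth over $A$ and $U=Y\times_AX$, then
\begin{equation}\label{e:supp}
\bE^w(U)=E^{w+c}_U(Y).
\end{equation}

\begin{proposition}\label{p:known}
Let $U$ be smooth over $X$ and let $Z\subset U$ be closed.
\begin{enumerate}
\item The homotopy groups of $\bH^w_Z(U)$ are the higher Chow groups of $Z$, for cycles of codimension $w$ in $U$. In particular $\bH_Z^w(U)$ is connective, and $\pi_0$ is generated by such cycles. It vanishes if $\operatorname{codim}Z>w$. If $\operatorname{codim}Z\ge w$, it is the free abelian group on the components of codimension $w$.
\item For $E=\KGL$ we have $\bE_Z(U)=K_Z(U)$.
\item If $Y$ is smooth over $\Z$, then $\MGL^w(Y)$ and $f_w\KGL(Y)$ are $(w-\dim Y)$-connective.
\item $H=\MGL/(a_1,a_2,\dots)$, where the $a_j$ are generators of the Lazard ring. Thus the fibre of $\MGL\to H$ is built from the $\MGL\tw j$, $j\ge1$, by colimits and extensions.
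\end{enumerate}
\end{proposition}

Part (1) is \cite[Theorem 1.1]{Ta}, part (2) is \cite[Theorem 13.6.3]{CD}, and part (4) is the theorem of Bachmann and Hopkins \cite{BH}. For $f_w\KGL$, part (3) is \cite[Theorem 1.1]{BEM}. For $\MGL$ it is a dimension count. If a sheaf $\mathcal F$ is $b$-connective, then $L\mathcal F(Y)$ is $(b-\dim Y)$-connective. Now $\MGL^w(Y)$ is a filtered colimit of retracts of spectra $L\mathcal F(Y\times(\PP^1)^a)$, with $\mathcal F$ the suspension spectrum of a Thom space of rank $a+w$.

\begin{lemma}\label{l:nak}
Let $\Phi$ be a colimit-preserving functor from $\SH(\Z)$ to spectra. Assume that $\Phi(\MGL\tw w)$ is $(w-d)$-connective for some $d$ and all $w$. Fix $n$, and suppose that $m$ is the lowest degree in which one of the $\Phi(\MGL\tw w)$, $w\ge n$, has nonzero homotopy. Then
$$\pi_m\Phi(\MGL\tw w)\to\pi_m\Phi(H\tw w)$$
is nonzero for some $w\ge n$.
\end{lemma}

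\begin{proof}
Take the largest $w$ for which the source is nonzero. By Proposition~\ref{p:known}(4), the fibre of $\Phi(\MGL\tw w)\to\Phi(H\tw w)$ is $(m+1)$-connective. So the map is injective on $\pi_m$.
\end{proof}

Applying this to $\Phi(E)=\bE(U)$, we find that $\bM^w(U)$ is connective for every $w$ and every open $U\subset X\times\A^k$.

\section{Quasi-smooth morphisms}

A morphism of derived schemes is \emph{quasi-smooth} if it is locally of finite presentation and its cotangent complex has Tor-amplitude at most one. A projective quasi-smooth morphism $M\to V$ of virtual codimension $w$ has a class $[M]\in\pi_0H^w_Z(V)$, for any closed $Z$ containing its image. The corresponding Gysin maps are compatible with composition and derived base change \cite[\S3]{Kh}. The class of the derived zero locus of a section of a vector bundle is the localized Euler class of that section.

If $V$ is an $X$-scheme, we also write $[M]$ for the image of this class under the map $H_X\to\bH$ given by the fundamental class of $i$. We use derived blow-ups as in \cite{KR}, and ample bundles on derived schemes as in \cite{An}.

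\begin{lemma}\label{l:qs}
Any morphism from a derived scheme $M$, quasi-smooth over $\Z$, to a regular scheme $U$ is quasi-smooth.
\end{lemma}

\begin{proof}
Let $k$ be a residue field of $M$. The complex $\mathbb L_{k/U}$ has homology in degrees $\le1$, and $\mathbb L_{k/M}$ has homology in degrees $\le2$. The triangle $\mathbb L_{M/U}\otimes k\to\mathbb L_{k/U}\to\mathbb L_{k/M}$ gives the result.
\end{proof}

\section{Polyhedra}

Let $I$ be a product of algebraic simplices. A \emph{polyhedron} $\Pi\subset I$ is a reduced union of proper faces. Its ideal is generated by monomials in the barycentric coordinates. We write $|\Pi|$ for the corresponding topological polyhedron.

For $Y$ smooth over $X\times I$ put $Y_\Pi=Y\times_I\Pi$. Compatible functions on the schemes $Y_F$, where $F$ runs over the faces of $\Pi$, glue to a function on $Y_\Pi$. Descent for closed covers gives
$$\bE^w(Y_\Pi)=\holim_F\bE^w(Y_F).$$
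In particular \eqref{e:supp} holds for $U_\Pi\subset Y_\Pi$ when $Y$ is smooth over $A\times I$. It takes the class of $M\to U_\Pi$ to the class of $M\to Y_\Pi$.

\begin{definition}
A class in $\pi_0\bH^w(Y_\Pi)$ is \emph{geometric} if it is an integral combination of classes of projective quasi-smooth morphisms $M\to Y_\Pi$.
\end{definition}

The letter $\rho$ will always denote a morphism $I\to I$ that maps each face into itself. We write $Y^\rho$ for the base change of $Y$ along $\rho$. Classes on $Y_\Pi$ pull back to $Y^\rho_\Pi$, and geometric classes remain geometric.

For each $N$ there is a $\rho$ with $\rho^*t\in(t^N)$ for every barycentric coordinate $t$. Indeed, expanding a large power of $1=\sum t_j$ gives $1=\sum t_j^Np_j$, and we may put $\rho^*t_j=t_j^Np_j$.

\section{Complete intersection models}

\begin{proposition}\label{p:lci}
Every integral scheme $Z$ admits a projective birational morphism $Z'\to Z$ with $Z'$ integral and a local complete intersection.
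\end{proposition}

The construction combines MacLane's expansions in key polynomials \cite{Mac} with toric modifications of the kind used in tropical compactification \cite{Te}.

A \emph{pair} is an integral projective local complete intersection scheme $B$ with finitely many effective Cartier divisors, called its boundary divisors. We require that, at every point, the equations $x_1,\dots,x_r$ of the boundary divisors through that point form a regular sequence. A rational function is \emph{monomial} if it is everywhere locally a unit times a Laurent monomial in the $x_j$.

A \emph{toric modification} is a sequence of blow-ups of intersections of two boundary divisors. With the strict transforms and the exceptional divisors as boundary, the result $B'$ is again a pair. Locally it is the pullback, along $(x_1,\dots,x_r)$, of a monomial map $\A^r\to\A^r$ with exponent matrix in $GL_r(\Z)$.

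Finitely many monomial functions become totally ordered by divisibility at each point of a suitable toric modification. We recall the standard argument. Split the boundary divisors into connected components, and write the divisor of one ratio as $\sum a_jD_j$. Among the intersecting $D_j,D_k$ with $a_j>0>a_k$, choose two for which $(\max(a_j,-a_k),\min(a_j,-a_k))$ is lexicographically largest, and blow up their intersection. All the new intersections have smaller invariant, so the process ends.

\begin{lemma}\label{l:trans}
Let $b'\in B'$ lie over $b\in B$. Let $f=\sum\varepsilon_j\mu_j$, where the $\varepsilon_j$ are units at $b$ and the $\mu_j$ are distinct Laurent monomials in $x_1,\dots,x_r$. If $\mu_0$ divides every $\mu_j$ at $b'$, then $f/\mu_0$ is a nonzerodivisor modulo the boundary equations at $b'$.

The same holds if $B$ is locally the product of a pair $B_0$ with $\Gm$, the $\varepsilon_j$ come from $B_0$, and the $\mu_j$ may also involve the coordinate of $\Gm$.
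\end{lemma}

\begin{proof}
Near $b'$, the intersection of the boundary divisors through $b'$ is open in the product of $\{x_1=\dots=x_r=0\}$ with a torus. In the second case we take this locus in $B_0$ and count $\Gm$ as part of the torus. The $\mu_j/\mu_0$ restrict either to zero or to distinct characters. So $f/\mu_0$ restricts to a Laurent polynomial with a unit coefficient, which is a nonzerodivisor.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lci}]
We claim that any finitely many nonzero elements of a finitely generated field $k$ are monomial on some pair with function field $k$. Apply this to the ratios of the nonzero projective coordinates of $Z$. After a toric modification the pair maps birationally onto the closure of $Z$, and the proposition follows.

For prime fields use $\Spec\Z$ or $\Spec\mathbb F_p$. It remains to pass from a field $k_0$ to a simple extension.

\emph{The case $k=k_0(\theta)$.} Choose a finite set $\mathcal S$ of monic irreducible polynomials containing $\theta$ and the factors of the given elements. For $\varphi,f\in\mathcal S$ with $\deg\varphi\le\deg f$, write
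$$f=\sum_j c_j\varphi^j,\qquad \deg c_j<\deg\varphi.$$
By descending induction on $\deg\varphi$, enlarge $\mathcal S$ to a finite set containing the irreducible factors of all these nonzero $c_j$. Order it by degree as $f_1=\theta,f_2,\dots$. Choose a pair $B_0$ for $k_0$ on which the leading coefficients of the $c_j$ and of the given elements are monomial. Let $B_1=B_0\times\PP^1$, with $\theta=0$ and $\theta=\infty$ added to the boundary.

We construct $B_s$ from $B_{s-1}$ by making a toric modification and then adding one boundary divisor $D_s$, so that $f_s$ becomes monomial. For each $\varphi=f_t$ with $t<s$, the nonzero terms $c_j\varphi^j$ of the expansion of $f_s$ are monomial on $B_{s-1}$. Choose a toric modification $B'$ on which they are locally totally ordered.

Let $b'\in B'$. Suppose that its image in $B_t$ lies on $D_t$ for some $2\le t<s$, and take the largest such $t$. Near $b'$, the map $B'\to B_t$ is then a toric modification. Expand $f_s$ in powers of $\varphi=f_t$. On $B_t$ the monomials $c_j$ do not involve the equation of $D_t$, whereas $\varphi$ involves it to the first power. Hence the terms have distinct monomials, and Lemma~\ref{l:trans} applies. If there is no such $t$, then $B'\to B_1$ is a toric modification near $b'$, and the lemma applies to the expansion in powers of $\theta$.

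Thus $f_s$ is locally a monomial times a regular function which is a nonzerodivisor modulo the boundary equations. These functions cut out the schematic closure $D_s$ of the zero scheme of $f_s$ in the complement of the boundary. So $D_s$ is a Cartier divisor, and adding it to the boundary gives the pair $B_s$.

\emph{The case $k=k_0[\theta]/(f)$, $\deg f\ge2$.} Represent the given elements by polynomials of degree less than $\deg f$. Carry out the construction above with $f=f_s$ as the last member of $\mathcal S$. The divisor $D_s$ is integral with function field $k$, since $f$ is monic and irreducible. With the traces of the other boundary divisors it is a pair, and the given elements are monomial on it.
\end{proof}

\section{Filtrations}\label{s:filt}

For $E\in\SH(\Z)$ and $U\in Sm/X$ put
$$Q_nE(U)=\colim_W\bE_W(U\times\A^n),\qquad R_nE(U)=\colim_W\bE(U\times\A^n-W),$$
where $W$ runs over the closed subsets quasi-finite over $U$. There is a cofibre sequence $Q_nE\to\bE\to R_nE$.

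By Proposition~\ref{p:known}(1), $Q_n(H\tw w)=0$ for $w<n$. The same result shows that $Q_n(H\tw n)(U)$ is the free abelian group on the integral $W$ that dominate a component of $U$. Since $U$ is regular, this is the group $z_{\rm equi}(\A^n,0)(U)$ of \cite{SV}. The pullback maps agree as well: this can be checked over the generic point of $X$, where it is the usual compatibility of cycle classes over a field. Thus
\begin{equation}\label{e:equi}
Q_n(H\tw n)=z_{\rm equi}(\A^n,0).
\end{equation}

\subsection*{The Borel--Moore filtration}
Its $n$-th term $\mathcal B^n$ is the presheaf $\bE$ for $E=f_n\KGL$. Its layers are the $\bH^n$. Up to indexing, this is the filtration of \cite{Ta}.

\subsection*{The Friedlander--Suslin filtration}
Put $\mathcal K^n=C_*Q_n\KGL$. By Proposition~\ref{p:known}(2), this is the singular complex of $K$-theory with quasi-finite supports. The map $\mathcal K^n\to\mathcal K^{n-1}$ is restriction to $x_n=0$.

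\subsection*{Grayson's filtration}
Let $Y$ be a product of copies of $\A^1$ and $\Gm$. Put $\mathcal P(Y)(U)=\colim_WK_W(U\times Y)$, where now $W$ is finite over $U$. This is covariant in $Y$. For affine $U$, d\'evissage and the resolution theorem identify it with the $K$-theory of the $\OO(U\times Y)$-modules that are finitely generated and projective over $\OO(U)$. For $Y=\Gm^n$ these are projective modules with $n$ commuting automorphisms. Put
$$\mathcal W^n=\Sigma^nL\mathcal P(\Gm^{\wedge n}).$$
The map $\mathcal W^n\to\mathcal W^{n-1}$ takes the last automorphism to the loop that it defines. By \cite{Gr}, the layers are the motivic localizations of Grayson's complexes $\Z^{Gr}(n)[2n]$.

\chapter{Comparison of the filtrations}

In Steps 1 and 2, $Y$ is smooth over $X\times I$ and $\Pi\subset I$ is a polyhedron. These two steps will be applied both to $X$ and to $\Spec\Z$ in place of $X$.

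\section*{Step 1}

Suppose that a cycle meets $Y_\Pi$ inside a divisor as a set. We arrange that this holds for derived schemes.

\begin{proposition}\label{p:1}
Let $D\subset Y$ be the zero scheme of a section $h$ of a line bundle. Let $Z\subset Y$ be a closed subset with $Z\cap Y_\Pi\subset D$, and let $a\in\pi_0\bH^w_Z(Y)$. For a suitable $\rho$, the restriction of $\rho^*a$ to $\pi_0\bH^w_D(Y^\rho_\Pi)$ is a combination of classes of projective quasi-smooth morphisms $M\to Y^\rho_\Pi$ for which $M\to Y$ factors through $D$.
\end{proposition}

\begin{proof}
Let $\tau_1,\dots,\tau_l$ be monomials generating the ideal $\mathfrak a$ of $\Pi$. On $Z_{\rm red}$ we have $h^N\in\mathfrak a$ locally, for some $N$. Choose $\rho$ with $\rho^*t\in(t^{Nl})$ for all $t$. After this base change, $h^N\in\mathfrak a^{Nl}$ on $Z_{\rm red}$. By Proposition~\ref{p:known}(1), we may now assume that $Z$ is integral of codimension $w$ and that $a$ is its cycle class.

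Let $Z'\to Z$ be any model as in Proposition~\ref{p:lci}. By Lemma~\ref{l:qs}, the map $Z'\to Y$ is quasi-smooth. Its class is $a$, as one sees at the generic point of $Z$. So the restriction of $a$ is the class of the derived fibre product $M=Z'\times_I\Pi$. If $h$ vanishes on $Z$, we are done.

Otherwise choose $Z'$ to dominate the normalized blow-up of $\mathfrak a$ in $Z$. Then $\mathfrak a\OO_{Z'}=\OO(-C)$ for a Cartier divisor $C$, and $h$ vanishes on $lC$. Let $e$ be the canonical section of $\OO(C)$. Write $\tau=ey$, where $y:\OO^l\to\OO(-C)$ is surjective. Multiplication by $e^{l-j}$ in degree $j$ defines a map of Koszul complexes
$$\mathrm{Kos}(y)\otimes\OO(-lC)\longrightarrow\mathrm{Kos}(\tau).$$
Its source is acyclic. Hence $e^l$ is null-homotopic on the derived zero locus of $\tau$ in $Z'$. The scheme $M$ maps to that locus. It therefore maps to $lC$, and so to $D$.
\end{proof}

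The Koszul argument is the one familiar from the Brian\c con--Skoda theorem \cite{LT}.

\section*{Step 2}

Let $g_1,\dots,g_r$ be sections of a line bundle $\mathcal L$ on $Y$. Let $V$ be their zero scheme and $V^{\rm der}$ their derived zero scheme. Following the Cayley trick, put
$$q:P=Y\times\PP^{r-1}\to Y,\qquad D=\Bigl\{\sum g_jy_j=0\Bigr\},\qquad J(g)=P-D.$$
Then $J(g)$ is an affine bundle over $Y-V$. It is an affine scheme if each open set $\{g_j\ne0\}$ is affine.

\begin{proposition}\label{p:2}
Let $\beta\in\pi_1\bH^w((Y-V)_\Pi)$, with boundary $\partial\beta\in\pi_0\bH^w_V(Y_\Pi)$. Suppose that the pullback of $\beta$ to $J(g)_\Pi$ extends to a Zariski neighbourhood $\Omega$ of $J(g)_\Pi$ in $J(g)$. Then for a suitable $\rho$, the class $\rho^*\partial\beta$ is a combination of classes of projective quasi-smooth morphisms $M\to Y^\rho_\Pi$ for which $M\to Y$ factors through $V^{\rm der}$.
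\end{proposition}

\begin{proof}
Put $Z=P-\Omega$, so that $Z\cap P_\Pi\subset D$. The boundary of the extension is a class in $\pi_0\bH^w_Z(P)$. It restricts to the image of $q^*\partial\beta$ in $\pi_0\bH^w_D(P_\Pi)$. By Proposition~\ref{p:1}, after a base change $\rho$ this image is $\sum n_j[M_j]$, where each $M_j$ maps to $D$.

Let $\mathcal N$ be the kernel of $y:\mathcal L^{\oplus r}\to\mathcal L(1)$. On $D$, the tuple $g$ is a section $\sigma$ of $\mathcal N$ with zero set $q^{-1}V$. Multiplication by its localized Euler class is a map
$$\pi_0\bH^w_D(P_\Pi)\longrightarrow\pi_0\bH^{w+r-1}_{q^{-1}V}(P_\Pi).$$
It sends the image of $q^*\partial\beta$ to $c_{r-1}(\mathcal N)\,q^*\partial\beta$. It sends $[M_j]$ to the class of the derived zero locus $M_j'$ of $\sigma$ on $M_j$, and $M_j'$ maps to $V^{\rm der}$. Since $q_*c_{r-1}(\mathcal N)=\pm1$, we get $\partial\beta=\pm\sum n_j[M_j']$.
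\end{proof}

\section*{Step 3}

We verify the extension hypothesis for classes that come from cobordism. A bar denotes the image of a class under $\MGL\to H$.

\begin{lemma}\label{l:sphere}
Let $\mathcal Y$ be a finite homotopy colimit of smooth $\Z$-schemes, and let $\beta\in\pi_1\MGL^v(\mathcal Y)$ with $v\ge1$. There are a smooth projective $p:S\to\Spec\Z$, of relative dimension $s$, and a map of motivic spaces
$$\mathcal Y\times S\longrightarrow\A^{v+s}-0$$
such that the pullback $\beta'$ of the canonical class in $\pi_1H^{v+s}(\A^{v+s}-0)$ satisfies $p_*\beta'=\pm\bar\beta$.
\end{lemma}

\begin{proof}
By compactness, $\beta$ factors through $\Sigma^{-1}\mathrm{Th}(\mathcal Q)\tw{v-a}$, where $\mathcal Q$ is the quotient bundle of rank $a$ on a Grassmannian $G$. Choose an exact sequence
$$0\to\mathcal E\to\OO^N\to\mathcal Q\oplus T_G\to0.$$
By Atiyah duality, the dual of $\mathrm{Th}(\mathcal Q)$ is $\mathrm{Th}(\mathcal E)\tw{-N}$. The scheme $S_0=\PP(\mathcal E\oplus\OO)$ has relative dimension $s_0=N-a$ and collapses onto $\mathrm{Th}(\mathcal E)$. We obtain a stable map
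$$\Sigma^\infty(\mathcal Y\times S_0)_+\longrightarrow\Sigma^{-1}\mathbf 1\tw{v+s_0}=\Sigma^\infty(\A^{v+s_0}-0).$$
The Thom class of $\mathcal Q$ corresponds to a generator of $H_{2s_0,s_0}(\mathrm{Th}(\mathcal E))=\Z$. The image of the fundamental class of $S_0$ is also a generator. This gives the required formula for the stable map.

By compactness again, this map comes from an unstable one after smashing with $(\PP^1)^{\wedge b}$ for some $b$. Take $S=S_0\times\PP^b$ and use the collapse $\PP^b\to\PP^b/\PP^{b-1}$.
\end{proof}

Let $\Pi_0$ be the boundary of $I_0=\Delta^{m+1}$. Let $\Delta'$ be the simplex whose vertices are the faces of $\Pi_0$, and put $I=I_0\times\Delta'$. Define
$$\Pi=\bigcup_{F_0\subset\dots\subset F_j}F_0\times[F_0,\dots,F_j]\subset I,$$
where the union is over chains of faces of $\Pi_0$. The projection $|\Pi|\to|\Pi_0|$ is a homotopy equivalence: it is the map from the homotopy colimit of the faces to their union. Schemes over $I_0$ will be pulled back to $I$ without change of notation.

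\begin{proposition}\label{p:3}
Let $U\subset X\times I_0\times\A^n$ be open, and let $\alpha\in\pi_0\bM^w(U_{\Pi_0})$ with $w\ge1$. There are a smooth projective $p:S\to\Spec\Z$, a class $\gamma$ on $(U\times S)_\Pi$ with $p_*\gamma=\bar\alpha|_{U_\Pi}$, an affine bundle $U'\to U\times S$ with $U'$ affine, and a map $\rho$, such that $\rho^*\gamma$ becomes geometric on $(U')^\rho_\Pi$.
\end{proposition}

\begin{proof}
Let $W$ be the complement of $U$, and put $Y=(A_0\times I_0\times\A^n-W)\times\A^1$. By \eqref{e:supp}, $\alpha$ lies in $\pi_0\MGL^{w+c}_U(Y_{\Pi_0})$. Its image in $\pi_0\MGL^{w+c}(Y_{\Pi_0})$ is zero, as we see by restricting to $1\in\A^1$. Hence $\alpha=\partial\beta$ for a class $\beta$ on $(Y-U)_{\Pi_0}$.

Apply Lemma~\ref{l:sphere} to the homotopy colimit of the $(Y-U)_F$. This gives $S$, a map to $\A^N-0$, and a class $\beta'$. Let $\gamma$ be the pullback of $\pm\partial\beta'$ to $\Pi$.

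By Jouanolou's trick there is an affine bundle $Y'\to Y\times S$ with $Y'$ affine. Let $U'$ be the preimage of $U\times S$, and let the functions $g_1,\dots,g_r$ generate its ideal. The scheme $J=J(g)$ is affine and smooth over $I_0$.

For a smooth $\Z$-algebra $R$, the motivic mapping space from $\Spec R$ to $\A^N-0$ is the simplicial set $\mathrm{Um}_N(R[\Delta^\bullet])$ of unimodular rows. This is \cite[Theorem 4.2.1]{AHW}, since the quadric $\sum x_jy_j=1$ is an affine bundle over $\A^N-0$. The simplicial set is Kan. Indeed, by the Lindel--Popescu theorem the kernel of a row over $R[\Delta^j]$ is extended from $R$, so $\mathrm{Um}_N(R[\Delta^\bullet])$ is a disjoint union of orbits of vertices under the simplicial group $GL_N(R[\Delta^\bullet])$.

Our map from the homotopy colimit of the $J_F$ to $\A^N-0$ is therefore represented by a vertex of the Bousfield--Kan homotopy limit of these simplicial sets. Such a vertex is a compatible family of unimodular rows on the schemes $J_{F_0}\times[F_0,\dots,F_j]$. The rows glue to a unimodular row on $J_\Pi$, whose class is the pullback of $\beta'$. Lift its entries to $J\times\Delta'$. The lifted row is unimodular near $J_\Pi$, so Proposition~\ref{p:2} applies over $\Spec\Z$.

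After a base change $\rho$, the class $\gamma$ is thus represented by projective quasi-smooth morphisms $M\to Y'_\Pi$ that map to $V^{\rm der}$.

There is a retraction $V^{\rm der}\to U'$ over $Y'$. To see this, note that $\mathbb L_{U'/Y'}=\mathcal C[1]$ for a projective module $\mathcal C$. The obstructions to lifting along the Postnikov tower of $\OO(V^{\rm der})$ lie in the groups $\mathrm{Ext}^j(\mathcal C,\pi_j)$ with $j\ge1$, and these vanish. So each $M\to Y'_\Pi$ factors through $U'_\Pi$. The map $M\to U'_\Pi$ is quasi-smooth, because this can be checked after derived base change to each face, where Lemma~\ref{l:qs} applies.
\end{proof}

\section*{Step 4}

A second use of Step 2 removes the affine bundle.

\begin{proposition}\label{p:4}
Let $U$ be smooth over $X\times I$, and let $U'\to U$ be an affine bundle with $U'$ affine. If $\gamma\in\pi_0\bH^w(U_\Pi)$ becomes geometric on $U'_\Pi$, then $\rho^*\gamma$ is geometric for some $\rho$.
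\end{proposition}

\begin{proof}
Pullback to $U'_\Pi$ is bijective, and maps $\rho$ can be composed. So we may assume that the pullback of $\gamma$ is a single class $[M]$.

Embed $M$ in $U'_\Pi\times\PP^k$. A twist of the normal bundle is globally generated, and so defines a map from $M$ to a Grassmannian $G$. Put $S=\PP^k\times G$. The normal bundle of $M$ in $U'_\Pi\times S$ is an extension of two bundles pulled back from $S$. The class of this embedding comes from a class $\delta$ on $(U\times S)_\Pi$, whose pushforward is $\gamma$. It suffices to treat $\delta$.

Choose sections $f_1,\dots,f_r$ generating an ample bundle on $U\times S$, with affine nonvanishing loci. Then $J=J(f)$ is affine, so its projection lifts to a map $J\to U'\times S$. The derived pullback $M_0\subset J_\Pi$ of $M$ represents $\delta$ on $J_\Pi$. Since $M_0$ is affine, the extension above splits on it. Hence its normal bundle is the restriction of a vector bundle $\mathcal E$ on $J$.

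Lift the isomorphism from $\mathcal E^\vee|_{M_0}$ to the conormal bundle to a map from $\mathcal E^\vee|_{J_\Pi}$ to the fibre of $\OO_{J_\Pi}\to\OO_{M_0}$. This gives a section $s$ of $\mathcal E$ on $J_\Pi$ and a closed immersion of $M_0$ into its derived zero locus. The immersion is an isomorphism on conormal bundles, so it is also open. Extend $s$ to $J$. Choose a function $z$ on $J$ which, on the classical zero scheme of $s$ in $J_\Pi$, equals $1$ on $M_0$ and $0$ elsewhere.

Let $u$ be the coordinate of $\Gm$, and put $v=1+(u-1)z$. Let $\Omega\subset J\times\Gm$ be the complement of $\{s=0,\ v=0\}$. It contains $J_\Pi\times\Gm$. The function $v$ is a unit on the derived zero locus of $s$ in $\Omega$. The Gysin image of its class $\{v\}$ is a class on $\Omega$ that extends $\delta\times\{u\}$.

Apply Proposition~\ref{p:2} with
$$Y=U\times S\times\A^1,\qquad g_j=uf_j,\qquad\beta=\delta\times\{u\}.$$
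Here $J(g)=J\times\Gm$, and $\partial\beta$ is, up to sign, the Gysin image of $\delta$ along $u=0$. After a base change $\rho$, it is represented by quasi-smooth schemes projective over $Y_\Pi$ and supported over $u=0$. They are then projective and quasi-smooth over $(U\times S)_\Pi$. Pushing forward along $\A^1$ shows that $\rho^*\delta$ is geometric.
\end{proof}

\section*{Step 5}

We now move geometric classes. As in Chow's moving lemma, each stage lowers the excess dimension by one. The base may be singular.

\begin{proposition}\label{p:5}
Let $M\to V$ be projective and quasi-smooth of virtual codimension $w\ge1$. There is a closed subset $\Sigma\subset V\times\A^N$, for some $N$, whose fibres over $V$ have dimension at most $N-w$ and outside which the pullback of $[M]$ vanishes.
\end{proposition}

\begin{proof}
Consider more generally a projective quasi-smooth $M\to V\times\A^N$ of virtual codimension $w$. We argue by induction on
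$$\epsilon(M)=\max_{v\in V}\dim M_v-(N-w),$$
allowing $N$ to grow. If $\epsilon(M)\le0$, take for $\Sigma$ the image of $M$.

Otherwise embed $M$ in $P=V\times\A^N\times\PP^k$, with virtual codimension $r=w+k$. Let $\pi:\tilde P\to P$ be the derived blow-up of $M$. It is quasi-smooth, and its exceptional divisor $C$ is a $\PP^{r-1}$-bundle over $M$. Therefore
$$[M]=(-1)^{r-1}\pi_*\bigl(c_1(\OO(C))^r\bigr),\qquad\dim\tilde P_v\le\max(N+k,\ \dim M_v+r-1).$$
Write $\OO(C)$ as a ratio of globally generated line bundles and expand the power. We are reduced to the pushforward of $c_1(\mathcal L_1)\cdots c_1(\mathcal L_r)$, with every $\mathcal L_j$ globally generated.

Choose a surjection $\OO^{N'}\to\bigoplus\mathcal L_j$. Let $M'\subset\tilde P\times\A^{N'}$ be the total space of its kernel. It is the zero locus of the universal section, so the pushforward in question pulls back to the class of $M'\to V\times\A^{N+N'}$. Since $\dim M'_v=\dim\tilde P_v+N'-r$, we have $\epsilon(M')\le\epsilon(M)-1$.
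\end{proof}

The extra variables are removed by Nagata's substitution.

\begin{lemma}\label{l:nagata}
Let $n\ge1$, and let $\Sigma\subset V\times\A^{n+N}$ be closed, with fibres over $V$ of dimension at most $N$. There is a morphism $\psi:\A^n\to\A^N$ over $\Z$ whose graph meets every fibre of $\Sigma$ in a finite set.
\end{lemma}

\begin{proof}
By induction it suffices to substitute for the last coordinate $x_{k+1}$, where $k=n+N-1$, in such a way that the graph contains no positive-dimensional component of a geometric fibre. By B\'ezout's theorem, the degrees of these components have a common bound $d$. Take the graph
$$x_{k+1}=\sum_{j=1}^kx_j^{(d+1)^j}.$$
If it contained such a component, it would contain an integral curve of degree at most $d$. At some place of this curve, one of $x_1,\dots,x_k$ has a pole. All coordinates have poles of order at most $d$ there. Among the terms of the sum that have a pole, the one of largest index therefore dominates. So $x_{k+1}$ has a pole of order greater than $d$, a contradiction.
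\end{proof}

\section*{Step 6}

\begin{proposition}\label{p:6}
For $w\ge n$ we have $C_*R_n(H\tw w)(X)=0$.
\end{proposition}

\begin{proof}
Since $R_0=0$, assume $n\ge1$. The functor $\Phi(E)=C_*R_nE(X)$ preserves colimits. By Proposition~\ref{p:known}(3), there is a $d$ such that $R_n(\MGL\tw w)(X\times\Delta^k)$ is $(w-d-k)$-connective. So $\Phi(\MGL\tw w)$ is $(w-d)$-connective. We will show that
$$\pi_m\Phi(\MGL\tw w)\longrightarrow\pi_m\Phi(H\tw w)$$
is zero for all $m$ and all $w\ge n$. Lemma~\ref{l:nak} then gives $\Phi(\MGL\tw w)=0$ for $w\ge n$, and Proposition~\ref{p:known}(4) gives the result.

Write $R=R_n(\MGL\tw w)$. For a presheaf $\mathcal F$ and a polyhedron $\Pi$, put $\mathcal F(\Pi)=\holim_F\mathcal F(X\times F)$. Since $C_*R$ is homotopy invariant, $C_*R(\Pi)$ is the spectrum of maps from $|\Pi|$ to $C_*R(X)$.

Let $\xi\in\pi_mC_*R(X)$. The spectra $R(X\times\Delta^k)$ are connective, by the remark after Lemma~\ref{l:nak}. So we may assume $m\ge0$, and $\xi$ comes from the $m$-skeleton. That skeleton is naturally the $m$-fold suspension of the fibre of $R(X\times\Delta^m)\to R(\partial\Delta^m)$. Regard $\Delta^m$ as one face of $\Pi_0=\partial\Delta^{m+1}$, and extend by zero over the other faces. We get a class $\alpha\in\pi_0R(\Pi_0)$ whose image in $\pi_0C_*R(\Pi_0)$ is $\xi$, viewed as a map from $|\Pi_0|=S^m$.

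Represent $\alpha$ in $\pi_0\bM^w(U_{\Pi_0})$, where $U$ is the complement of a closed subset of $X\times I_0\times\A^n$ quasi-finite over $X\times I_0$. Apply Propositions~\ref{p:3} and~\ref{p:4}, and push forward along $S$. For some $\rho$, the pullback of $\bar\alpha$ to
$$U^\rho_\Pi=X\times\Pi\times\A^n-W$$
is geometric. Here $W$ is quasi-finite over $X\times\Pi$.

By Proposition~\ref{p:5}, this class vanishes outside a closed subset $\Sigma\subset U^\rho_\Pi\times\A^N$ with fibres over $U^\rho_\Pi$ of dimension at most $N-w$. The union $\Sigma\cup(W\times\A^N)$ is closed in $X\times\Pi\times\A^{n+N}$. Its fibres over $X\times\Pi$ have dimension at most $N$, because $w\ge n$. Restrict to the graph given by Lemma~\ref{l:nagata}. We find that the class vanishes outside a closed subset of $X\times\Pi\times\A^n$ that is quasi-finite over $X\times\Pi$.

Thus $\bar\alpha$ maps to zero in $\pi_0R_n(H\tw w)(\Pi)$, and hence in $\pi_0C_*R_n(H\tw w)(\Pi)$. But $\rho$ preserves faces and $|\Pi|\to|\Pi_0|$ is a homotopy equivalence. So $\Pi\xrightarrow{\rho}\Pi\to\Pi_0$ induces an equivalence on every homotopy invariant presheaf, and $\bar\xi=0$.
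\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{p:6} and \eqref{e:equi}, the map
$$C_*z_{\rm equi}(\A^n,0)(X)\longrightarrow\bH^n(X)$$
is an equivalence. With Proposition~\ref{p:known}(1), this proves the first assertion.

Proposition~\ref{p:6} also gives $\Phi(f_n\KGL)=\Phi(f_w\KGL)$ for all $w\ge n$. The connectivity of the right side tends to infinity with $w$, so $\Phi(f_n\KGL)=0$. On the other hand, $Q_n$ kills the layers $H\tw w$ with $w<n$. It therefore kills $\KGL/f_n\KGL$. Hence both maps in
\begin{equation}\label{e:zig}
\mathcal K^n\longleftarrow C_*Q_n(f_n\KGL)\longrightarrow\mathcal B^n
\end{equation}
are equivalences on $X$. The second map forgets supports and restricts to the origin of $\A^n$. Both are maps of towers, where in the middle we combine restriction to $x_n=0$ with $f_n\KGL\to f_{n-1}\KGL$.
\end{proof}

\section*{Step 7}

Theorem A applies to every $U\in Sm/X$ in place of $X$. So \eqref{e:zig} consists of equivalences of presheaves, and $\mathcal K^n$ satisfies Nisnevich descent. In other words $\mathcal K^n=LQ_n\KGL$. It remains to compare this with $\mathcal W^n$. The splitting of supports and the scaling homotopy used below are those of \cite[Steps 5 and 6]{Po}.

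\begin{proposition}\label{p:7}
The towers $\mathcal W^*$ and $LQ_*\KGL$ are equivalent.
\end{proposition}

\begin{proof}
Let $\mathcal V^n$ be the total cofibre of the cube obtained by applying $\mathcal P$ to $(\Gm\to\A^1)^n$. Restriction to $x_n=0$ makes $\mathcal V^*$ a tower.

Scaling a coordinate shows that direct image along $\A^1\to\mathrm{pt}$ is a $C_*$-equivalence in each variable. The cube $(\Gm\to\mathrm{pt})^n$ has total cofibre $\Sigma^n\mathcal P(\Gm^{\wedge n})$. Hence $L\mathcal V^n=\mathcal W^n$.

We check the transition maps. The derived restriction of a module to $x_n=0$ is the cone of multiplication by $x_n$. By additivity, this functor induces a canonically null map on $K$-theory. When $x_n$ is invertible the cone is acyclic, which gives a second null-homotopy. The two differ by the loop defined by the automorphism $x_n$. So the transition map is Grayson's up to sign, and signs do not affect the equivalence class of a tower.

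Let $Q_n^0$ be defined like $Q_n\KGL$, using only supports disjoint from the zero section. Pullback along $(x,t)\mapsto tx$ preserves this family of supports and makes them empty at $t=0$. Hence $C_*Q_n^0=0$. There is a natural map of towers
$$\mathcal V^n\longrightarrow Q_n\KGL/Q_n^0,$$
and it suffices to show that it is an equivalence on stalks.

Over a henselian local scheme, a quasi-finite support is the disjoint union of finite local pieces and a piece with empty closed fibre. The only piece that can meet the zero section is the finite local one through the origin of the closed fibre. Both stalks are therefore the colimit of $K_W$ over the finite local $W$ through that point.
\end{proof}

\begin{proof}[Proof of Theorem B]
The equivalence of filtrations follows from Proposition~\ref{p:7}. Theorem A gives the $E_2$-term, and Proposition~\ref{p:known}(3) gives strong convergence.

The proof of Proposition~\ref{p:7}, with cycles in place of $K$-theory, gives
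$$L\Z_{tr}(\Gm^{\wedge n})[n]=Lz_{\rm equi}(\A^n,0)=\bH^n.$$
The left side is $L\Z(n)[2n]$. Morphisms from $\Z$ in $DM^{\rm eff}(X)$ are computed by the motivic localization of the underlying complex of sheaves \cite[\S\S10--11]{CD}. This proves the last assertion.
\end{proof}

\end{document}
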